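# The Eyring–Kramers law for the Ising model on random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the Ising ferromagnet on a random $d$-regular graph, with degree, temperature and field fixed. We determine the metastable transition time and the spectral gap up to a factor $1+o(1)$, and we prove that the transition time is asymptotically exponential. The result holds for every $d\ge3$, every temperature between the critical and reconstruction thresholds, and every field below the spinodal. At zero field this range is optimal. The prefactor involves the short cycles of the graph and the rate at which damage spreads in the unstable Gibbs state of the infinite tree.

## 1. Introduction

### 1.1 Previous results

Bianchi, Bovier and Ioffe [3] proved an Eyring–Kramers formula for the random field Curie–Weiss model. They presented it as a first case of a larger problem: to find sharp asymptotics for kinetic Ising models when the temperature is fixed and there is no exact low-dimensional reduction. Their proof, like those in [4, 5, 7], uses the mean-field structure, which makes finitely many block magnetizations exactly or almost Markovian. Already on dense Erdős–Rényi graphs, the estimates of [8, 22] lose a constant or a polynomial factor.

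On random graphs of bounded degree much less was known.

* The zero-temperature limit was treated in [14, 15].
* At fixed temperature, mixing is fast in the interior of the tree uniqueness region [9, 28]. It is exponentially slow at low temperature and small field [9, 17].
* Can, van der Hofstad and Kumagai [9] found the mixing time up to a polynomial factor for the *annealed* model, which reduces to a birth-and-death chain.
* Gheissari, Perkins and Yap [18] computed the large deviation rate function of the magnetization up to the reconstruction threshold. For large $d$ and $\beta\le c/\sqrt d$, they combined this with [2] to control the dynamics up to factors $e^{o(n)}$.
* Fast relaxation from biased initial states is proved in [19, 25, 29]. Transition rates are studied numerically in [11].

We prove the full Eyring–Kramers law for the quenched model. To our knowledge it is the first such law for an Ising model of bounded degree at fixed temperature.

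### 1.2 The model

Fix $d\ge3$, and let $G_n$ be a uniformly random simple $d$-regular graph on $n$ vertices. For $\sigma\in\{\pm1\}^n$ put
$$w(\sigma)=\exp\Big(\beta\sum_{xy\in E(G_n)}\sigma_x\sigma_y+h\sum_x\sigma_x\Big),\qquad m(\sigma)=\frac1n\sum_x\sigma_x .$$
Let $\mu\propto w$ be the Gibbs measure.

Time is continuous. If the neighbouring spins of $x$ sum to $j$, the flip rate $c_x(\sigma)$ is $c^+(j)$ when $\sigma_x=-1$ and $c^-(j)$ when $\sigma_x=+1$. We assume that $c^\pm>0$, that $c^+$ is nondecreasing and $c^-$ is nonincreasing, and that $c^+(j)/c^-(j)=e^{2(\beta j+h)}$. This covers heat-bath and Metropolis dynamics.

Let $f(u)=\operatorname{artanh}(\tanh\beta\tanh u)$ and $\Lambda(u)=h+(d-1)f(u)$. We always work in the metastable region
$$\beta>\beta_c=\operatorname{artanh}\tfrac1{d-1},\qquad |h|<h_c=\max_{u>0}\big((d-1)f(u)-u\big).$$
There $\Lambda$ has three fixed points $u_-<u_0<u_+$. For $i\in\{-,0,+\}$, let $\nu_i$ be the Markov chain on the $d$-regular tree $\mathbb T$ whose edge law is proportional to $e^{\beta ab+u_i(a+b)}$. Each $\nu_i$ is a Gibbs measure, and $\nu_\pm$ are the extremal plus and minus states. Put
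$$m_i=\tanh(u_i+f(u_i)),\qquad \theta_i=f'(u_i).$$
Under $\nu_i$ the spins have mean $m_i$ and covariances $(1-m_i^2)\theta_i^{\operatorname{dist}(x,y)}$. We have $(d-1)\theta_\pm<1<(d-1)\theta_0$. The Bethe free energies are
$$\varphi_i=\log\sum_{a=\pm1}e^{ha}\big(2\cosh(u_i+\beta a)\big)^d-\frac d2\log\big(2e^\beta\cosh 2u_i+2e^{-\beta}\big).$$

Our hypothesis is

> **(H)** $\nu_0$ is extremal and $(d-1)\theta_0^2<1$.

By Martin's non-reconstruction theorem [26], a two-state chain on $\mathbb T$ is extremal if $(d-1)(\sqrt{p_{++}p_{--}}-\sqrt{p_{+-}p_{-+}})^2\le1$. For $\nu_0$ the square equals $\theta_0\tanh\beta$, and $\theta_0\le\tanh\beta$. So (H) holds whenever $(d-1)\theta_0\tanh\beta<1$. In particular it holds

* for all $|h|<h_c$, if $\beta<\beta_r=\operatorname{artanh}(1/\sqrt{d-1})$;
* for every $\beta>\beta_c$, if $|h|$ is close enough to $h_c$, since then $(d-1)\theta_0$ is close to $1$.

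The prefactor has two ingredients.

**Cycles.** Let $N_j$ be the number of $j$-cycles of $G_n$, and let $\ell_j=(d-1)^j/2j$. For a sequence $k_n\to\infty$ that grows slowly enough, put
$$W_i=\prod_{j=1}^{k_n}(1+\theta_i^j)^{N_j}e^{-\ell_j\theta_i^j},\qquad Z_i=\frac{W_i\,e^{n\varphi_i}}{\sqrt{|1-(d-1)\theta_i|}}.\tag{1}$$
The counts $N_j$, $j\ge3$, are asymptotically independent Poisson variables of means $\ell_j$. Under (H), $\sum_j\ell_j\theta_i^{2j}<\infty$, so $(W_-,W_0,W_+)$ converges in law to a vector with entries in $(0,\infty)$.

**Damage.** Sample $\sigma$ from $\nu_0$. Run two monotonically coupled copies of the dynamics on $\mathbb T$, one from $\sigma$ and one from $\sigma$ with the root $o$ flipped. Let $D(t)$ be the expected number of sites at which they differ at time $t$.

### 1.3 Results

Write $\ominus$ and $\oplus$ for the all-minus and all-plus configurations.

**Theorem 1.** *Assume (H). Then $\lambda=\lim_{t\to\infty}t^{-1}\log D(t)$ exists and lies in $(0,\infty)$. Put*
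$$T_\pm=\frac{2\pi}{\lambda}\frac{Z_\pm}{Z_0}=\frac{2\pi}{\lambda}\sqrt{\frac{(d-1)\theta_0-1}{1-(d-1)\theta_\pm}}\;\frac{W_\pm}{W_0}\;e^{n(\varphi_\pm-\varphi_0)},\qquad \frac1T=\frac1{T_-}+\frac1{T_+}.$$
*The following limits hold in probability over $G_n$, for every $z>0$.*

*(a) Fix $\bar m\in(m_0,m_+)$, and let $\tau$ be the first time at which $m(\sigma_t)\ge\bar m$. Then*
$$\mathbb E_\ominus\tau/T_-\to1,\qquad \mathbb P_\ominus(\tau>zT_-)\to e^{-z}.$$
*The mirror statement holds from $\oplus$, with $T_+$.*

*(b) The spectral gap satisfies $T\cdot\mathrm{gap}\to1$, and*
$$\max_{\sigma,\sigma'}\big\|\mathbb P_\sigma(\sigma_{zT}\in\cdot)-\mathbb P_{\sigma'}(\sigma_{zT}\in\cdot)\big\|_{TV}\to e^{-z}.$$

Let $\Delta=\min(\varphi_-,\varphi_+)-\varphi_0$ be the Bethe barrier. It is positive by (5) below.

**Theorem 2.** *If $(d-1)\theta_0^2\ge1$, then $e^{n\Delta}\,\mathrm{gap}\to0$ in probability. If $(d-1)\theta_0^2>1$, there is $c>0$ such that $\mathrm{gap}\le e^{-n(\Delta+c)}$ with probability tending to one.*

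At $h=0$ we have $\theta_0=\tanh\beta$. So for $\beta>\beta_c$, the relaxation time is of order $e^{n\Delta}$ if and only if $\beta<\beta_r$. We do not determine the exponent when (H) fails.

### 1.4 Method

That the prefactor should be the growth rate of an unstable mode goes back to Langer [23]. Here no finite set of observables evolves autonomously, so this mode has to be constructed. We show that the linearized dynamics at $\nu_0$ has exactly one unstable mode (Sections 2 and 4). Applying polynomials in the generator to the magnetization then gives a reaction coordinate, from which we compute a capacity (Section 5). Finally, a trajectory leaving the saddle upwards dominates a copy that is held at the saddle, and this forces it into the plus phase (Section 6). No estimate for mixing at fixed magnetization is needed.

We borrow the potential theory of [5, 6], small subgraph conditioning [21] with the truncation used in [12, 18], and concentration by Stein's method [10]. We also use the entropy argument of [20], expansion to exclude mixed phases as in [27], and repeated coupling attempts as in [4].

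**Notation.** Write $w(\psi)=\sum_\sigma w(\sigma)\psi(\sigma)$, and let $\sigma^x$ be $\sigma$ flipped at $x$. Put
$$\nabla_x\psi=\psi(\sigma^x)-\psi(\sigma),\qquad L=\sum_xc_x\nabla_x,\qquad\Gamma(\psi,\psi')=\tfrac12\sum_xc_x\nabla_x\psi\,\nabla_x\psi' .$$
The Dirichlet form is $\mathcal E(\psi,\psi')=w(\Gamma(\psi,\psi'))=-w(\psi L\psi')$. Positive constants $c,C$ do not depend on $n$.

We couple all chains as follows. Take independent unit-intensity Poisson processes of up-marks and down-marks $(x,t,U)$. An up-mark sets $\sigma_x=+1$ if $U$ is at most the current value of $c^+$ at $x$. Down-marks act symmetrically. Every mark preserves the coordinatewise order.

We assume (H) in Sections 2 and 4–7.

## 2. The unstable state on the tree

### 2.1 Messages

For directed edges of $\mathbb T$ define
$$u^0_{x\to y}=\sigma_x\cdot\infty,\qquad u^{k+1}_{x\to y}=h+\sum_{z\sim x,\,z\ne y}f(u^k_{z\to x}),$$
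where $f(\pm\infty)=\pm\beta$. These are increasing functions of $\sigma$. Under any Gibbs measure, the mean of $\sigma_x$ given the spins at distance at least $k$ from $x$ is
$$\mathsf m^k_x=\tanh\Big(h+\sum_{z\sim x}f(u^{k-1}_{z\to x})\Big).$$
The law of $(\sigma_x,\sigma_y)$ given the spins at distance at least $k$ from the edge $xy$ is proportional to $\exp(\beta\sigma_x\sigma_y+u^k_{x\to y}\sigma_x+u^k_{y\to x}\sigma_y)$.

By reverse martingale convergence, the messages therefore have almost sure limits $u_{x\to y}$. The limits solve the same recursion. They lie in $[u_-,u_+]$, because the iterates of $\Lambda$ from $\pm\infty$ converge to $u_\pm$. They determine the conditional law of $\sigma$ given the tail field, and on the event $\{u\equiv u_i\}$ this law is $\nu_i$. If $\nu_i$ is extremal, then $\nu_i$-almost surely $u\equiv u_i$ and $\mathsf m^k_x\to m_i$.

**Lemma 3.** *Let $\sigma,\sigma'$ be random configurations and let $J\in\{0,1\}$ be random, with joint law invariant under $\operatorname{Aut}\mathbb T$. Suppose that $\sigma$ is Gibbs. Suppose that, given $J=1$, $\sigma'$ has law $\nu_0$ and $\sigma\ge\sigma'$. Then on $\{J=1\}$, almost surely $u(\sigma)\equiv u_0$ or $u(\sigma)\equiv u_+$.*

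*Proof.* On $\{J=1\}$, monotonicity gives $u_{x\to y}(\sigma)\in[u_0,u_+]$. The recursion and invariance give $\mathbb E[J(\Lambda(u_{x\to y})-u_{x\to y})]=0$. Since $\Lambda(u)>u$ on $(u_0,u_+)$, every message equals $u_0$ or $u_+$. The recursion then forces each message to equal all of its inputs. As $d\ge3$, this links all directed edges. ∎

### 2.2 The linearized dynamics

Let $P_t$ be the semigroup on $\mathbb T$, and let $\mathsf A$ be the adjacency operator. We use the following standard facts [24, Chapters I and IV]. The measure $\nu_0$ is reversible. For continuous $\psi$ with $\sum_y\|\nabla_y\psi\|_\infty<\infty$, we have $\partial_tP_t\psi=LP_t\psi=P_tL\psi$ and
$$\|\nabla_yP_t\psi\|_\infty\le\sum_z\big(e^{Ct(I+\mathsf A)}\big)_{yz}\|\nabla_z\psi\|_\infty .$$
This bound justifies the exchanges of sums and derivatives below.

A *field* is an $\operatorname{Aut}\mathbb T$-equivariant family $\psi=(\psi_x)_{x\in\mathbb T}$ of such functions. An example is $\bar\sigma_x=\sigma_x-m_0$. Define
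$$\mathsf D\psi=\sum_x\nabla_o\psi_x,\qquad\langle\psi,\psi'\rangle=\tfrac12\nu_0(c_o\,\mathsf D\psi\,\mathsf D\psi').$$
An invariant function of two vertices is symmetric. Hence
$$\langle\psi,\psi'\rangle=\sum_z\nu_0(\Gamma(\psi_o,\psi'_z)).$$
It follows that $P_t$ is symmetric for this nonnegative form, and so is $L$ on local fields. By monotonicity,
$$R(t):=\langle\bar\sigma,P_t\bar\sigma\rangle=\nu_0\Big(c_o\sum_x|\nabla_oP_t\bar\sigma_x|\Big),\qquad\text{so}\qquad cD(t)\le R(t)\le CD(t).$$

**Lemma 4.** *There is a finite positive measure $\rho$ on $\mathbb R$, with $\int e^{c|\omega|}d\rho<\infty$ for some $c>0$, such that*
$$R(t)=\int e^{t\omega}d\rho,\qquad\langle g(L)\bar\sigma,\tilde g(L)\bar\sigma\rangle=\int g\tilde g\,d\rho$$
*for all $t\ge0$ and all polynomials $g,\tilde g$. Moreover, $\rho((0,\infty))>0$.*

*Proof.* The kernel $R(t+t')=\langle P_t\bar\sigma,P_{t'}\bar\sigma\rangle$ is continuous and positive semidefinite. By the Bernstein–Widder theorem [30], $R$ is on $(0,\infty)$ the Laplace transform of a positive measure $\rho$. Differentiating and letting $t\downarrow0$ gives $\int\omega^kd\rho=\langle\bar\sigma,L^k\bar\sigma\rangle$. The function $L^k\bar\sigma_o$ is a sum of at most $d^kk!$ terms, each bounded by $C^{k+1}$ and depending on at most $1+kd$ spins. So the moments are at most $C^{k+1}k!$. This proves everything except the last claim, for which it suffices to show that $D$ is unbounded.

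Call a local field $\psi$ *centred* if $\psi_o$ has conditional mean zero given the spins outside some finite set. For centred $\psi$ and any field $\psi'$, put $Q(\psi,\psi')=\sum_z\nu_0(\psi_o\psi'_z)$. Subtract from $\psi'_z$ its value with that finite set turned to plus, and telescope over single flips. Since a flip changes $\nu_0$ by a bounded factor, the sum converges absolutely and
$$Q(\psi,\psi')^2\le C_\psi\langle\psi',\psi'\rangle.\tag{2}$$
On centred fields, $Q$ is symmetric.

*Step 1: $Q$ takes a negative value.* Let $\psi^k_x=\sigma_x-\mathsf m^k_x$, which is centred, and let $\Theta=(d-1)\theta_0>1$. By the conditional FKG inequality, $\nu_0(\psi_o^k\mathsf m^k_z)\ge0$. By FKG again, $\nu_0(\psi^k_o\sigma_z)\le\operatorname{Cov}(\sigma_o,\sigma_z)$. The left side vanishes when the distance $|z|$ from $o$ is at least $k$. Thus
$$Q(\psi^k,\psi^k)\le C\Theta^k .$$
Conditioning on all spins other than $\sigma_o$ gives
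$$Q(\psi^1,\psi^k)\le1-c\sum_{|z|=k}\nu_0(|\nabla_o\mathsf m_z^k|).$$

Let $o=x_0,\dots,x_k=z$ be the path to $z$. Flipping $o$ changes $u^j_{x_j\to x_{j+1}}$ by an amount $\delta_j$. Here $\delta_1=2\beta$ and $\delta_{j+1}=f'(\tilde u_j)\delta_j$, where $\tilde u_j$ is within $\delta_j\le2\beta(\tanh\beta)^{j-1}$ of that message. The messages are bounded and converge in probability to $u_0$. Therefore $\nu_0(\log|\nabla_o\mathsf m^k_z|)=k\log\theta_0+o(k)$.

By Jensen's inequality, $Q(\psi^1,\psi^k)\le-\Theta^{k-o(k)}$. For large $k$ this violates the Cauchy–Schwarz inequality. Hence some linear combination $\psi$ of $\psi^1$ and $\psi^k$ has $Q(\psi,\psi)<0$.

*Step 2: growth.* Let $y(t)=-Q(\psi,P_t\psi)$. Then $y(0)>0$ and, by (2),
$$y'(t)=\langle P_{t/2}\psi,P_{t/2}\psi\rangle\ge y(t/2)^2/C_\psi .$$
So $y(t)\to\infty$. Since $\psi$ is local, the coupling gives $\nu_0(|\mathsf DP_{t}\psi|)\le CD(t)$. Using (2) once more,
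$$y(t)^2\le C\langle\psi,P_{2t}\psi\rangle\le CD(2t).$$
Thus $D$ is unbounded. ∎

## 3. Equilibrium estimates

In this section $\mathbb E$ refers to the configuration model. This model is simple with probability bounded below, so convergence in probability transfers to $G_n$.

### 3.1 Moments

Colour the vertices with $q$ colours in positive proportions $\pi$. Give an edge with colours $a,b$ a symmetric weight $M_{ab}>0$. Let $y$ be the unique positive solution of $y_a(My)_a=\pi_a$. Put $P_{ab}=y_aM_{ab}y_b$, and let $\Pi_{ab}=P_{ab}/\pi_a$ act on the mean-zero subspace of $L^2(\pi)$.

**Lemma 5.** *Uniformly for $\pi$ in compact subsets of the open simplex,*
$$\mathbb E\prod_{\rm edges}M_{ab}\sim\det(I+\Pi)^{-1/2}\prod_a(\pi_a/y_a)^{dn\pi_a}.\tag{3}$$
*For every $\pi$, the left side is at most $n^C$ times the last product.*

*Proof.* Let $N=dn$. The sum over matchings of half-edges is $\prod_a(N\pi_a)!$ times the coefficient of $\prod_ax_a^{N\pi_a}$ in $\exp(\frac12\sum_{a,b} M_{ab}x_ax_b)$.

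Take independent Poisson numbers of edges of type $\{a,b\}$, with mean $NP_{ab}$ for $a\neq b$ and $NP_{aa}/2$ for $a=b$. The coefficient equals $e^{N/2}\prod_a(\sqrt Ny_a)^{-N\pi_a}$ times the probability that the half-edge counts equal their mean $N\pi$. These counts have covariance $N(\operatorname{diag}\pi+P)$ and even sum. By the local limit theorem, the probability is asymptotic to
$$2(2\pi N)^{-q/2}\Big(2\det(I+\Pi)\prod_a\pi_a\Big)^{-1/2}.$$
Divide by $(N-1)!!\sim\sqrt2(N/e)^{N/2}$ and apply Stirling's formula. For the general bound, replace the probability by $1$. ∎

After we include the number of colourings, the exponential rate is
$$\Phi(\pi)=\sum_a\pi_a\big((d-1)\log\pi_a-d\log y_a\big).$$
Differentiating the equation for $y$ gives $\delta\pi/\pi=(I+\Pi)\,\delta\log y$ and $\sum_a\pi_a\,\delta\log y_a=0$. So $\Phi$ has gradient $(d-1)\log\pi-d\log y$. Its Hessian, as a form in $\delta\pi/\pi\in L^2(\pi)$, is
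$$-(I-(d-1)\Pi)(I+\Pi)^{-1}.\tag{4}$$

For the Ising weights, write $y_a\propto e^{ua}$. Then $m=\tanh(u+f(u))$, and $\Pi$ is multiplication by $\theta=f'(u)$. The rate $\varphi(m)=\Phi+hm$ satisfies
$$\varphi'(m)=\Lambda(u)-u,\qquad\varphi''(m)=\frac{(d-1)\theta-1}{(1+\theta)(1-m^2)},\qquad\varphi(m_i)=\varphi_i .\tag{5}$$
So its only critical points are the maxima $m_\pm$ and the minimum $m_0$.

Put $\gamma=\varphi''(m_0)>0$. Fix $\kappa$ such that $\varphi(m)-\varphi_0\le\frac{\kappa-1}2(m-m_0)^2$ for all $m$; then $\kappa>\gamma$. Define
$$X=\sqrt n\,(m(\sigma)-m_0),\qquad\hat\mu\propto w\,e^{-\kappa X^2/2}.$$
The probability measure $\hat\mu$ is concentrated at the saddle.

### 3.2 Good graph sequences

A *local statistic* is the average over vertices $x$ of a fixed function of a rooted ball of fixed radius around $x$, together with its spins.

Consider a deterministic sequence of simple $d$-regular graphs, together with numbers $Z_i=e^{n\varphi_i+o(n)}$. Call it *good* if the following hold.

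* **(G1)** For each $k$, all but $o(n)$ balls of radius $k$ are trees. All adjacency eigenvalues but one have modulus at most $d-c$.
* **(G2)** $w(m(\sigma)=m)\le n^Ce^{n\varphi(m)}$ for all $m$. Also $w(m<m_0)\sim Z_-$ and $w(m\ge m_0)\sim Z_+$.
* **(G3)** For all $t\in\mathbb R$, $\ w(e^{-\kappa X^2/2+tX})\sim Z_0\sqrt{\gamma/(\kappa-\gamma)}\;e^{t^2/(2(\kappa-\gamma))}$.
* **(G4)** For each local statistic and each $\eta>0$, the $\hat\mu$-probability that it differs from its $\nu_0$-mean by more than $\eta$ is exponentially small in $n$.

**Proposition 6.** *Under (H), every subsequence of $(G_n)$ has a further subsequence that is almost surely good, with $Z_i$ given by (1).*

*Proof.* Let $\chi$ be one of $1_{m<m_0}$, $e^{-\kappa X^2/2+tX}$ and $1_{m\ge m_0}$. Let $i$ be $-$, $0$ or $+$ accordingly. By (3), (5) and Laplace's method, $\mathbb Ew(\chi)$ has the asymptotics claimed in (G2) and (G3), with $W_i$ replaced by $1$.

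Introduce the planted law
$$\mathbb P^*(G,\sigma)=\mathbb P(G)\,w(\sigma)\chi(\sigma)/\mathbb Ew(\chi).$$
It has the following two properties, neither of which needs (H).

**(P1)** *Local statistics are exponentially concentrated at their $\nu_i$-means.* The magnetization is exponentially concentrated at $m_i$ by Lemma 5. The edge-type proportions are exponentially concentrated at $P$ by the Poisson representation in its proof. Given $\sigma$ and these proportions, the matching is obtained from a fixed one by uniformly permuting the half-edges of each sign. Exploring a ball shows that the conditional mean of a local statistic is close to its $\nu_i$-mean. A transposition changes the statistic by $O(1/n)$, so Azuma's inequality applies.

**(P2)** *The counts $N_j$ converge to independent Poisson variables with means $\ell_j(1+\theta_i^j)$.* In the same conditioned matching, each sequence of spins $a_1,\dots,a_j$ around a cycle contributes $\ell_j\prod_l(P_{a_la_{l+1}}/\pi_{a_l})+o(1)$ to the mean. Summing gives the trace $1+\theta_i^j$. Joint factorial moments factorize, because overlapping cycles have more edges than vertices and contribute $O(1/n)$.

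*The overlap.* Write $[\cdot]$ for $\mathbb E^*(\cdot\mid G)$, and let $x,y$ be independent uniform vertices. When $m(\sigma)=m_i+o(1)$, changing boundedly many spins changes $\chi$ by a factor $1+o(1)$. So, given $G$ and the spins at distance at least $k$ from $x$ and $y$, the mean of $\sigma_x\sigma_y$ is $\mathsf m_x^k\mathsf m_y^k+o(1)$ in probability. By (P1) and extremality of $\nu_i$, letting $n\to\infty$ and then $k\to\infty$ gives $[\sigma_x\sigma_y]\to m_i^2$. In the same way $[\sigma_x]\to m_i$.

The first two moments of the overlap $n^{-1}\sum_x\sigma_x\sigma_x'$ of two conditionally independent samples are the averages of $[\sigma_x]^2$ and $[\sigma_x\sigma_y]^2$. Hence the overlap tends to $m_i^2$ in probability.

*The second moment.* Call a pair $(\sigma,\sigma')$ *central* if its magnetizations and overlap are within $\eta_n$ of $m_i,m_i,m_i^2$. Let $\mathcal A$ be the set of graphs on which central pairs carry a fraction at least $1-\eta_n$ of $w(\chi)^2$. If $\eta_n\to0$ slowly, then $\mathbb P^*(\mathcal A)\to1$. So $R_n=1_{\mathcal A}\,w(\chi)/\mathbb Ew(\chi)$ differs from $w(\chi)/\mathbb Ew(\chi)$ by $o(1)$ in $L^1$.

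Apply Lemma 5 to pairs of spins, with both magnetizations fixed. At the product colouring, the rate $\Phi$ is the sum of the two single rates. Its gradient is also additive, so it vanishes in the overlap direction. The eigenvalues of $\Pi$ there are $\theta,\theta',\theta\theta'$, and the overlap direction is the eigenvector for $\theta\theta'$. By (3) and (4), the sum over central overlaps is at most the product of the two first moments times
$$(1+o(1))\,(1+\theta\theta')^{-1/2}\Big(\frac{1-(d-1)\theta\theta'}{1+\theta\theta'}\Big)^{-1/2}.$$
Therefore
$$\limsup\mathbb ER_n^2\le(1-(d-1)\theta_i^2)^{-1/2}=\exp\sum_{j\ge1}\ell_j\theta_i^{2j}.$$

By (P2), for fixed values of the counts, $\mathbb E(R_n\mid N_1,\dots,N_k)$ converges to $\prod_{j\le k}(1+\theta_i^j)^{N_j}e^{-\ell_j\theta_i^j}$. By Fatou's lemma, its second moment is asymptotically at least $\exp\sum_{j\le k}\ell_j\theta_i^{2j}$. So the expected conditional variance of $R_n$ vanishes as $n\to\infty$ and then $k\to\infty$. This proves that $w(\chi)/(W_i\,\mathbb Ew(\chi))\to1$ in probability.

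Markov's inequality now gives the first part of (G2) and, with (P1), gives (G4). For (G1) use the cycle counts and Friedman's theorem [16]: the nontrivial eigenvalues have modulus at most $2\sqrt{d-1}+o(1)$ in probability. Countably many conditions suffice, since (G3) for rational $t$ implies (G3) by convexity. A diagonal argument finishes the proof. ∎

It is therefore enough to prove Theorem 1 along a good sequence. **We fix one in Sections 4–7.**

## 4. The reaction coordinate

For a polynomial $g$ put
$$H_g=g(L)X,\qquad\bar g=\int g\,d\rho,\qquad q(g)=\int\omega g^2d\rho,\qquad v(g)=\kappa\bar g^2-q(g).$$
The function $H_g/\sqrt n$ is a local statistic. So $|H_g|\le C_g\sqrt n$ and $|\nabla_xH_g|\le C_g/\sqrt n$. Also $\Gamma(H_g,H_{\tilde g})$ is a local statistic, and by Lemma 4 its $\nu_0$-mean is $\int g\tilde g\,d\rho$.

**Lemma 7.** *(i) We have $q(g)\le\gamma\bar g^2$. Under $\hat\mu$, the pair $(X,LH_g)$ converges in law, with all moments, to $(\mathcal X,\gamma\bar g\mathcal X+\mathcal Y)$. Here $\mathcal X$ and $\mathcal Y$ are independent centred Gaussians of variances $1/(\kappa-\gamma)$ and $\gamma\bar g^2-q(g)$.*

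*(ii) For $\eta>0$ and $v'>v(g)$ there is $\varepsilon_0>0$ such that, for large $n$ and $0\le y\le\varepsilon_0\sqrt n$,*
$$\hat\mu\big(|LH_g-\kappa\bar gX|>\eta|X|+y\big)\le3e^{-y^2/(2v')}.$$

*Proof.* Write $H=H_g$ and $\tilde m=m(\sigma)-m_0$. The rates $\hat c_x=c_xe^{\kappa\sigma_x\tilde m}$ are reversible for $\hat\mu$, because $-\kappa n\tilde m^2/2+\kappa\sigma_x\tilde m$ does not depend on $\sigma_x$. Define $\hat\Gamma$ using these rates, and put
$$Y=-\sum_x\hat c_x\nabla_xH=\sqrt n\sinh(\kappa\tilde m)\,\Gamma(X,H)-\cosh(\kappa\tilde m)\,LH.\tag{6}$$
Reversibility gives $\hat\mu(Y\psi)=\hat\mu(\hat\Gamma(H,\psi))$ for every $\psi$.

From (6) we have $|Y|\le C\sqrt n$ and
$$\nabla_xY=\kappa\Gamma(X,H)\nabla_xX-\nabla_xLH+O\big((|\tilde m|+n^{-1})/\sqrt n\big).$$
So by (G4), $\hat\Gamma(H,Y)$ and $\hat\Gamma(H,X)$ are bounded and exponentially concentrated at $v(g)$ and $\bar g$ respectively.

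Take $\psi=e^{sY+tX}$ with $|s|,|t|\le\varepsilon\sqrt n$, and let $\hat\mu_{s,t}\propto\psi\hat\mu$. Then
$$\partial_s\log\hat\mu(\psi)=\hat\mu_{s,t}\big(s\hat\Gamma(H,Y)+t\hat\Gamma(H,X)\big)+O\big((s^2+t^2)/\sqrt n\big).$$
We have $\hat\mu_{s,t}\le e^{C\varepsilon n}\hat\mu$. So for any $\eta'>0$, a small enough $\varepsilon$ gives, for large $n$,
$$\big|\partial_s\log\hat\mu(\psi)-sv(g)-t\bar g\big|\le\eta'(|s|+|t|).\tag{7}$$

Integrate (7) in $s$ and use (G3). It follows that $(X,Y)$ converges, with all moments, to a centred Gaussian vector with variances $1/(\kappa-\gamma)$ and $v(g)$ and covariance $\bar g$. The conditional variance of its second coordinate is $v(g)-(\kappa-\gamma)\bar g^2=\gamma\bar g^2-q(g)$. This must be nonnegative.

Rewrite (6) as
$$LH=\sqrt n\tanh(\kappa\tilde m)\,\Gamma(X,H)-Y/\cosh(\kappa\tilde m).$$
Thus $|LH|\le C|X|+|Y|$, and $LH-(\kappa\bar gX-Y)\to0$ in probability. This proves (i).

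The same identity gives $|LH-\kappa\bar gX|\le\eta|X|+|Y|$ outside a set of exponentially small probability. Now (7) with $t=0$ and Chernoff's bound give (ii). ∎

**Corollary 8.** *The restriction of $\rho$ to $(0,\infty)$ is a single atom. Its location is $\lambda=\lim t^{-1}\log D(t)$.*

*Proof.* Since $\rho$ has an exponential moment, polynomials are dense in $L^2((1+\omega^4)\rho)$. So $q(g)\le\gamma\bar g^2$ holds on that whole space. If two disjoint subsets of $(0,\infty)$ had positive mass, some combination $g$ of their indicators would have $\bar g=0$ and $q(g)>0$. This is impossible. By Lemma 4 there is therefore exactly one atom $\lambda>0$, and $R(t)=\rho(\{\lambda\})e^{\lambda t}+O(1)$. ∎

In particular $\lambda=\sup_g q(g)/\int g^2d\rho$, with the supremum over polynomials. So $\lambda$ is an increasing limit of top eigenvalues of finite matrices built from the explicit finite sums $\langle\bar\sigma,L^k\bar\sigma\rangle$.

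**Proposition 9.** *There are constants $c_2>c_1>0$ and $c,C>0$ with the following property. Given $K\ge1$ and $\eta>0$, there are a polynomial $g$ and $\varepsilon_0>0$ as follows. For $0<\varepsilon\le\varepsilon_0$ put*
$$\xi=LH_g,\qquad r=L\xi-\lambda\xi,\qquad S=\{|m(\sigma)-m_0|<\varepsilon\},$$
$$\mathcal C=\{X\neq0,\ \ c_1\le\xi/X\le c_2,\ \ |r|\le\lambda|\xi|/2,\ \ \Gamma(\xi,\xi)\le2\lambda\}.$$
*Then:*

*(a) For large $n$ and all $x\ge0$, $\ w\big((S\setminus\mathcal C)\cap\{|X|\ge x\}\big)\le CZ_0e^{-cx^2}$.*

*(b) For large $n$, $\ w\big((|r|+|\Gamma(\xi,\xi)-\lambda|)1_{\mathcal N}\big)\le\eta Z_0$, where $\mathcal N=S\cap(\mathcal C^c\cup\{|\xi|\le K+3\})$.*

*(c) For continuous compactly supported $\psi$,*
$$w(\psi(\xi)1_S)/Z_0\to(2\pi)^{-1/2}\int\psi(u)e^{u^2/2}du .$$

*Proof.* Let $g_*=1_{\{\lambda\}}/\sqrt{\lambda\rho(\{\lambda\})}$, so that $q(g_*)=1$. Choose polynomials $g$ with $q(g)=1$ that approach $g_*$ in $L^2((1+\omega^4)\rho)$. Then $r=LH_{g_1}$, where $g_1=(\omega-\lambda)g$. Put $\alpha=\kappa\bar g_*$. As $g\to g_*$,
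$$\kappa\bar g\to\alpha,\qquad v(g)\to\alpha^2/\kappa-1,\qquad\int\omega^2g^2d\rho\to\lambda,\qquad\bar g_1\to0,\qquad q(g_1)\to0.\tag{8}$$
Set $v'=\alpha^2/\kappa-\frac12$ and $c_2=2\alpha$. Choose $c_1\in(0,\alpha/2)$ so small that
$$\kappa':=(\alpha-2c_1)^2/v'>\kappa .$$

Let $g$ be close to $g_*$. A configuration with $|X|\ge x>0$ lies in $\mathcal C$ provided that $\Gamma(\xi,\xi)\le2\lambda$ and
$$|\xi-\kappa\bar gX|\le\tfrac{c_1}2|X|+(\alpha-2c_1)x,\qquad|r-\kappa\bar g_1X|\le\tfrac{\lambda c_1}8|X|+\tfrac{\lambda c_1}4x .$$
Apply Lemma 7(ii) to $g$ and $g_1$, and use (G4) and (8). For small $\varepsilon_0$ this gives
$$\hat\mu\big(\mathcal C^c\cap\{|X|\ge x\}\big)\le7e^{-\kappa'x^2/2}\qquad(0\le x\le\varepsilon_0\sqrt n).$$

By (G3), $w\le CZ_0e^{\kappa X^2/2}\hat\mu$. Fix $p$ with $\kappa'(1-1/p)>\kappa$. Sum over the shells $j\le|X|<j+1$ and apply Hölder's inequality on each. For every function $\psi$ we obtain
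$$w\big(|\psi|\,1_{S\setminus\mathcal C}\,1_{|X|\ge x}\big)\le CZ_0\,e^{-cx^2}\,\|\psi\|_{L^p(\hat\mu)},$$
with $c,C,p$ independent of $g$. This proves (a).

On $\mathcal N\cap\mathcal C$ we have $|X|\le(K+3)/c_1$. Hence $w(|\psi|1_{\mathcal N})\le C_KZ_0\|\psi\|_{L^p(\hat\mu)}$, with $C_K$ independent of $g$. By Lemma 7(i), (G4) and (8), the limiting $L^p(\hat\mu)$ norms of $r$ and $\Gamma(\xi,\xi)-\lambda$ tend to $0$ as $g\to g_*$. This proves (b).

For (c), note that $\psi(\xi)$ vanishes on $\mathcal C$ when $|X|$ is large. So (a) allows us to truncate $X$. By Lemma 7(i) and (G3), the limit is
$$\sqrt{\gamma/2\pi}\int e^{\gamma x^2/2}\,\mathbb E\psi(\gamma\bar gx+\mathcal Y)\,dx,\qquad\operatorname{Var}\mathcal Y=\gamma\bar g^2-1 .$$
Evaluating the Gaussian convolution gives (c). ∎

## 5. The capacity

With $\xi,K,S$ as in Proposition 9, define
$$A=\{m\le m_0-\varepsilon\}\cup(S\cap\{\xi\le-K\}),\qquad B=\{m\ge m_0+\varepsilon\}\cup(S\cap\{\xi\ge K\}).$$
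Let $V$ equal $0$ on $A$ and $1$ on $B$, and satisfy $LV=0$ elsewhere. Put $\operatorname{cap}=\mathcal E(V,V)$.

We recall the standard identities [6, Chapter 7]. The function $V$ minimizes $\mathcal E$ among functions with its boundary values. The measures $\pi_A=1_Aw\,LV/\operatorname{cap}$ and $\pi_B=-1_Bw\,LV/\operatorname{cap}$ are probability measures. For every $\psi$,
$$\mathbb E_{\pi_A}\int_0^{\tau_B}\psi(\sigma_t)\,dt=\frac{w((1-V)\psi)}{\operatorname{cap}},\qquad\mathbb E_{\pi_B}\int_0^{\tau_A}\psi(\sigma_t)\,dt=\frac{w(V\psi)}{\operatorname{cap}}.\tag{9}$$
Take for $\psi$ the jump rate into a given point of $B$, and use reversibility. This shows that, started from $\pi_A$, the configuration $\sigma_{\tau_B}$ has law $\pi_B$.

**Proposition 10.** *Let $\delta>0$. If $K$ is large and $\eta$ is small, then for large $n$*
$$(1-\delta)\frac{\lambda Z_0}{2\pi}\le\operatorname{cap}\le(1+\delta)\frac{\lambda Z_0}{2\pi}.$$

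*Proof.* Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-K-1,K+1]$, and supported in $[-K-2,K+2]$, with $|\zeta'|\le2$. Let $F'(u)=(2\pi)^{-1/2}e^{-u^2/2}\zeta(u)$. Define $\Psi=F(\xi)$ on $S$, and $\Psi=F(\pm\infty)$ on $\{\pm(m-m_0)\ge\varepsilon\}$.

If a point of $S\cap\mathcal C$ is adjacent to $S^c$, then $\Psi$ and $F(\xi)$ are both constant on that point and its neighbours. The other boundary points of $S$ have weight at most $Z_0e^{-cn}$, by Proposition 9(a). So, up to errors $o(Z_0)$ in $L^1(w)$,
$$L\Psi=1_S\,L(F(\xi)),\qquad\Gamma(\Psi,\Psi)=1_S\,\Gamma(F(\xi),F(\xi)).$$

The jumps of $\xi$ are $O(n^{-1/2})$. Taylor's formula gives
$$L(F(\xi))=F'(\xi)(\lambda\xi+r)+F''(\xi)\Gamma(\xi,\xi),\qquad\Gamma(F(\xi),F(\xi))=F'(\xi)^2\Gamma(\xi,\xi),$$
with errors $O(n^{-1/2})$ supported on $\{|\xi|\le K+3\}$.

Now $uF'(u)+F''(u)=(2\pi)^{-1/2}e^{-u^2/2}\zeta'(u)$. At points of $S$ where $\zeta'(\xi)\ne0$, we have $V=1_{\xi>0}$. Since $\int_0^\infty\zeta'=-1$, parts (b) and (c) of Proposition 9 give
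$$\mathcal E(\Psi,V)=-w(VL\Psi)=Z_0\Big(\frac\lambda{2\pi}+O(\eta)\Big),\qquad\mathcal E(\Psi,\Psi)\le Z_0\Big(\frac\lambda{2\pi}+O(\eta)\Big).$$
The implied constants are absolute. The Cauchy–Schwarz inequality and the minimizing property of $V$ give
$$\frac{\mathcal E(\Psi,V)^2}{\mathcal E(\Psi,\Psi)}\le\operatorname{cap}\le\frac{\mathcal E(\Psi,\Psi)}{(F(K)-F(-K))^2}.$$
Finally, $F(K)-F(-K)\to1$ as $K\to\infty$. ∎

## 6. From the saddle to the phase

**Proposition 11.** *Let $\delta>0$. If $K$ is large and $\eta$ is small, there are times $t_n\in[n/2,n]$ such that, with $\mathbb P_{\pi_B}$-probability at least $1-\delta-o(1)$,*
$$m(\sigma_t)>m_0-\varepsilon\quad\text{for all }t\le t_n,\qquad m(\sigma_{t_n})=m_++o(1).$$
*The mirror statement holds for $\pi_A$.*

*Proof.* The two statements have the same proof, so we treat $\pi_B$. Take $K\ge16$.

Couple $\sigma_t$ with a chain $\sigma'_t$ that has the same starting point but ignores every up-mark that would lead to $X>n^{1/4}$. Then $\sigma'_t\le\sigma_t$. On $\{X\le n^{1/4}\}$, the chain $\sigma'$ is reversible for $w$.

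*Step 1: an exceptional set.* Let $\mathcal B$ consist of the configurations within one flip of $(S\setminus\mathcal C)\cap\{|X|\ge n^{1/8}\}$. By Proposition 9(a), $w(\mathcal B)\le CnZ_0e^{-cn^{1/4}}$. By Proposition 10,
$$\pi_B\le Cn\,w/Z_0.\tag{10}$$

Every point charged by $\pi_B$ has a neighbour outside $B$. If that neighbour has $X\ge n^{1/8}$, then it lies in $S$ and has $\xi<K$, so it is not in $\mathcal C$. Hence, with probability $1-o(1)$, the starting point has $X\le n^{1/8}+1$. It then lies in $S$ and has $\xi\ge K$. We discard all other starting points.

By invariance of $w$, the bound (10) now holds for the laws of both chains at all times. The total jump rate is $O(n)$. So the probability that either chain visits $\mathcal B$ during $[0,n]$ is at most $Cn^3w(\mathcal B)/Z_0=o(1)$.

*Step 2: $\sigma$ leaves $S$ at the top.* Let $\vartheta$ be the exit time of $\sigma_t$ from $U=S\cap\{\xi>K/2\}$. Then $\vartheta\le\tau_A$. For large $n$,
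$$Le^{-\xi}\le e^{-\xi}\big(-\lambda\xi-r+2\Gamma(\xi,\xi)\big).$$
In particular,
$$Le^{-\xi}\le0\quad\text{on }\mathcal C\cap\{\xi\ge8\}.\tag{11}$$
On $U$ we therefore have
$$Le^{-\xi}\le2e^{-K/2}\big(|r|+|\Gamma(\xi,\xi)-\lambda|\big)1_{\mathcal N},\qquad L\xi\ge\lambda K/4-|r|1_{\mathcal N}.$$
Apply Dynkin's formula to $e^{-\xi}$ and to $\xi$, and bound the error terms by (9) and Proposition 9(b). This gives
$$\mathbb P(\xi(\sigma_\vartheta)\le K/2)\le e^{-K/2}+2\eta Z_0/\operatorname{cap}\le\delta,\qquad\mathbb E\vartheta=O(\sqrt n).$$
A point of $U$ next to the lower boundary of $S$ has $\xi/X<0$, so it belongs to $\mathcal B$. Hence, with probability at least $1-\delta-o(1)$, the chain $\sigma$ first leaves $S$ at the top, and does so by time $n/2$.

*Step 3: neither chain falls back.* Let $c_3=c_1/(8c_2)$. Put $x=\varepsilon\sqrt n$ for $\sigma$, and $x=n^{1/4}$ for $\sigma'$. In the region $\{c_3x<X<x-1\}$, the chain in question has generator $L$.

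Consider an excursion that starts outside $\mathcal B$ with $|X-x/2|\le1$. Initially $\xi\ge c_1x/3$. If the excursion leaves the region at the bottom without meeting $\mathcal B$, it ends with $\xi\le c_1x/8$. By (11) and optional stopping, this has probability at most $e^{-c_1x/5}$.

Every descent from level $x-1$ to level $c_3x$ contains such an excursion, starting at a jump time. The expected number of jumps in $[0,n]$ is $O(n^2)$. So with probability $1-o(1)$ there is no descent.

The two chains agree until $X$ exceeds $n^{1/4}-1$. We conclude that there is an event $E$ of probability at least $1-\delta-o(1)$ on which $m(\sigma_t)>m_0-\varepsilon$ for all $t\le n$, and
$$m(\sigma_t)\ge m_0+c_3\varepsilon,\qquad0\le X(\sigma'_t)\le n^{1/4}\qquad\text{for }n/2\le t\le n.\tag{12}$$

*Step 4: a time at which $\sigma$ is locally Gibbs.* Let $p_t$ be the law of $\sigma_t$ under $\mathbb P_{\pi_B}$. Its entropy relative to $\mu$ is at most $Cn$, and it decreases at rate at least
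$$I_t=\sum_{x,\sigma}\Big(\sqrt{p_t(\sigma)c_x(\sigma)}-\sqrt{p_t(\sigma^x)c_x(\sigma^x)}\Big)^2 .$$
So there is $t_n\in[n/2,n]$ with $I_{t_n}\le C$. By Cauchy–Schwarz,
$$\frac1n\sum_{x,\sigma}\big|p_{t_n}(\sigma)c_x(\sigma)-p_{t_n}(\sigma^x)c_x(\sigma^x)\big|=O(n^{-1/2}).\tag{13}$$

Root the graph at a uniform vertex, and identify its tree-like balls with balls of $\mathbb T$ by uniformly random isomorphisms. Let $(\sigma,\sigma',J,\mathfrak m)$ be any subsequential limit in law of $(\sigma_{t_n},\sigma'_{t_n},1_E,m(\sigma_{t_n}))$. Its law is invariant under $\operatorname{Aut}\mathbb T$. By (13), the law of $\sigma$ satisfies detailed balance for single flips, so it is Gibbs.

By (10), (12) and (G3), the law of $\sigma'_{t_n}$ restricted to $E$ is at most $e^{o(n)}\hat\mu$. So by (G4), given $J=1$, the configuration $\sigma'$ has law $\nu_0$. Lemma 3 now shows that on $\{J=1\}$, either $u(\sigma)\equiv u_0$ or $u(\sigma)\equiv u_+$.

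*Step 5: identifying the phase.* Let $a_k=((\mathsf A/d)^k\sigma)(o)$. The eigenvalue bound in (G1) passes to the limit and gives $\mathbb E(a_k-\mathfrak m)^2\le(1-c/d)^{2k}$. Under $\nu_i$ the covariances decay, so $a_k\to m_i$ in $L^2$. Hence $\mathfrak m=m_i$ on the event $\{u(\sigma)\equiv u_i\}$.

By (12), $\mathfrak m>m_0$ on $\{J=1\}$. Therefore $\mathfrak m=m_+$ there. This holds for every subsequential limit, which proves the proposition. ∎

## 7. Proof of Theorem 1

The statement about $\lambda$ is Corollary 8.

Put $s_n=e^{n\Delta/2}$, so that $s_n=o(T)$. Let $\Omega_-=\{m<m_0\}$ and $\mu_-=\mu(\cdot\mid\Omega_-)$. Write $\sigma^\ominus_t$, $\sigma_t^\oplus$ and $\tilde\sigma_t$ for the coupled chains started from $\ominus$, $\oplus$ and $\mu_-$.

Invariance of $w$ and (G2) give the following fact.

**(†)** Suppose an initial sub-probability law is at most $e^{o(n)}\mu_-$. Then the probability of leaving $\Omega_-$ by time $s_n$ is at most $s_ne^{n(\varphi_0-\varphi_-)+o(n)}=o(1)$. Also, for each $\eta>0$, the probability that $m(\sigma_t)>m_-+\eta$ is $o(1)$, uniformly in $t\le s_n$.

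### 7.1 Loss of memory

**Lemma 12.** *Let $\sigma_t$ be any chain in the coupling. Let $E$ be an event determined by time $t_n\in[n/2,n]$, on which $m(\sigma_{t_n})\le m_-+o(1)$. Then on $E$, apart from probability $o(1)$, the chain stays in $\Omega_-$ during $[t_n,s_n]$ and $\sigma_{s_n}=\sigma^\ominus_{s_n}$. The mirror statement also holds.*

*Proof.* Ignoring all marks outside a tree-like ball lowers $\sigma^\ominus$. The lowered chain converges to the Gibbs measure of the ball with minus boundary condition. By (G1), it follows that $\mathbb Em(\sigma_t^\ominus)\ge m_--o(1)$ uniformly in $t\ge n/2$. We also have $\sigma^\ominus_t\le\tilde\sigma_t$. With (†), this gives $m(\sigma^\ominus_t)\to m_-$ in probability, uniformly for $t\in[n/2,s_n]$.

Both $\sigma_{t_n}$ and $\tilde\sigma_{t_n}$ dominate $\sigma^\ominus_{t_n}$. So, after removing probability $o(1)$ from $E$, these three configurations differ at $o(n)$ sites, and $\tilde\sigma_{t_n}\in\Omega_-$. On $\Omega_-$, the law of $\tilde\sigma_{t_n}$ is at most $\mu_-$. A Hamming ball of radius $o(n)$ has $e^{o(n)}$ points, whose weights agree up to a factor $e^{o(n)}$. Therefore the law of $\sigma_{t_n}$ on $E$ is at most $e^{o(n)}\mu_-$.

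Now (†) shows that the chain stays in $\Omega_-$. It also shows that, for fixed $\eta>0$, the probability that $E$ occurs and $\sigma_t$ differs from $\sigma^\ominus_t$ at more than $\eta n$ sites is $o(1)$, uniformly for $t\in[n,s_n]$.

When there are $k$ disagreements, their number decreases at rate at least $ck$ and increases at rate at most $Ck$. By comparison with a branching process, they all disappear within unit time with probability at least $e^{-Ck}$. The chains merge only once, so summing over integer times in $[n,s_n]$ gives
$$(s_n-n)\,\mathbb P\big(E,\ \sigma_{s_n}\ne\sigma^\ominus_{s_n}\big)\le o(s_n)+e^{C\eta n}.$$
Choose $\eta$ with $C\eta<\Delta/2$. ∎

### 7.2 The exponential law

Fix $m_1\in(m_0,\bar m]$ with $\varphi(m_1)<\varphi_-$. Let $\tau_1$ be the hitting time of $\{m\ge m_1\}$, and put $p(t)=\mathbb P_\ominus(\tau_1>t)$.

By (†) and Lemma 12, $\tilde\sigma$ and $\sigma^\ominus$ have the same $\tau_1$ with probability $1-o(1)$. On the event that its own $\tau_1$ exceeds $t$, the law of $\tilde\sigma_t$ is at most $w1_{m<m_1}/w(\Omega_-)$. This measure is $\mu_-$ plus a measure of mass $o(1)$. So we can couple again at time $t$ with a fresh chain started from $\ominus$. We obtain
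$$p(t+t')=p(t)p(t')+o(1)\qquad\text{uniformly in }t,t'\ge0 .$$

Define $\varrho_n$ by $p(\varrho_n)=e^{-1}$. Then $p(z\varrho_n)\to e^{-z}$ for rational $z>0$, and hence for all $z>0$. By (†), $\varrho_n\ge s_n$ for large $n$. Monotonicity and the Markov property give
$$\max_\sigma\mathbb P_\sigma(\tau_1>k\varrho_n)\le e^{-k}\qquad(k\in\mathbb N).\tag{14}$$

### 7.3 The time scale

Fix a small $\delta>0$. Choose $A$ and $B$ as in Propositions 10 and 11, with $\varepsilon<m_1-m_0$. Run a chain $\sigma$ from $\pi_A$. Each of the following has probability at least $1-\delta-o(1)$.

1. The chain merges with $\sigma^\ominus$ before $\tau_1$. This follows from Proposition 11 for $\pi_A$ and Lemma 12.
2. We have $\tau_B\le\tau_1\le\tau\le\tau_B+n$. Moreover, by time $\tau_B+s_n$ the chain has merged with a chain started from $\oplus$ at time $\tau_B$. This follows from Proposition 11 and the mirror of Lemma 12, because $\sigma_{\tau_B}$ has law $\pi_B$.

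Together with (14), these give
$$\mathbb E_{\pi_A}\tau_B=\big(1+O(\sqrt\delta)+o(1)\big)\varrho_n .$$
On the other hand, $w(1-V)\sim Z_-$ by (G2), provided $\varepsilon$ is small. So (9) and Proposition 10 give
$$\mathbb E_{\pi_A}\tau_B=\frac{w(1-V)}{\operatorname{cap}}=\big(1+O(\delta)+o(1)\big)T_- .$$
Since $\delta$ is arbitrary, $\varrho_n\sim T_-$.

For the same reason, $\mathbb P_\ominus(\tau_1\le\tau\le\tau_1+n)\to1$. Thus $\tau/T_-$ converges in law to a standard exponential variable. As in (14), it has uniformly exponential tails, so its mean converges too. The argument from $\oplus$ is the same. This proves (a).

### 7.4 The spectral gap

Let $\tau_c$ be the merging time of $\sigma^\ominus$ and $\sigma^\oplus$. Let $\tau^\ominus$ and $\tau^\oplus$ be their transition times from part (a).

After time $\tau_B$, the chain $\sigma^\oplus$ lies between the two chains in item 2 above. Items 1 and 2 therefore show that $\tau_c\le\tau^\ominus+s_n$ with probability $1-o(1)$. By symmetry, the same holds with $\tau^\oplus$.

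The event $\{\tau^\oplus>t\}$ is increasing in the up-marks and decreasing in the down-marks. The event $\{\tau^\ominus>t\}$ has the opposite monotonicity. By Harris's inequality the two events are negatively correlated. Hence, by (a),
$$\mathbb P(\tau_c>zT)\le e^{-zT/T_-}\,e^{-zT/T_+}+o(1)=e^{-z}+o(1).$$

Let $\bar d(t)$ be the maximal total variation distance appearing in (b). All chains are sandwiched between $\sigma^\ominus$ and $\sigma^\oplus$, so $\bar d(t)\le\mathbb P(\tau_c>t)$. Applying the semigroup to an eigenfunction gives $\bar d(t)\ge e^{-t\cdot\mathrm{gap}}$.

Finally, use $V$ as a test function. Since $\operatorname{Var}_\mu V\ge\mu(A)\mu(B)$,
$$\mathrm{gap}\le\frac{\operatorname{cap}\cdot w(1)}{w(A)\,w(B)}\le\frac{1+\delta+o(1)}T .$$
As $\delta$ is arbitrary,
$$e^{-z}-o(1)\le e^{-zT\cdot\mathrm{gap}}\le\bar d(zT)\le e^{-z}+o(1).$$
This proves (b) along every good sequence. Proposition 6 completes the proof of Theorem 1. ∎

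## 8. Proof of Theorem 2

The proof of Proposition 6 for $i=\pm$ does not use (H), because $\nu_\pm$ are extremal and $(d-1)\theta_\pm^2<1$. So $e^{-n\varphi_\pm}w(\pm X\ge1)$ is bounded away from zero in probability. Let $\chi=e^{-\kappa X^2/2}$. The test function $\max(-1,\min(X,1))$ gives
$$\mathrm{gap}\le C\,w(\chi)\Big(\frac1{w(X\le-1)}+\frac1{w(X\ge1)}\Big)$$
with probability tending to one. Since $\mathbb Ew(\chi)=O(e^{n\varphi_0})$, it remains to bound $w(\chi)/\mathbb Ew(\chi)$. This ratio is the density of the planted graph law with respect to the configuration model.

Suppose $(d-1)\theta_0^2\ge1$. By (P2), the Hellinger affinity between the limiting laws of $(N_1,\dots,N_k)$ in the two models is
$$\exp\Big(-\frac12\sum_{j\le k}\ell_j\Big(\sqrt{1+\theta_0^j}-1\Big)^2\Big).$$
This tends to $0$ as $k\to\infty$. So the two graph laws are asymptotically singular, and the density tends to $0$ in probability. This proves the first claim.

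Now suppose $(d-1)\theta_0^2>1$. We use a correlation bound of the type in [1]. Let $\mathsf A_k$ be the matrix counting non-backtracking walks of length $k$. In terms of Chebyshev polynomials of the second kind,
$$\mathsf A_k=(d-1)^{k/2}\Big(U_k-\frac{U_{k-2}}{d-1}\Big)\Big(\frac{\mathsf A}{2\sqrt{d-1}}\Big);$$
see [13]. By Friedman's theorem, with probability tending to one, every $\sigma$ satisfies
$$n^{-1}\sigma^{\mathsf T}\mathsf A_k\sigma-d(d-1)^{k-1}m(\sigma)^2\le2(k+1)(d-1)^{k/2}.$$
Replace the two local statistics on the left by their $\nu_0$-means. The left side becomes $d(d-1)^{k-1}(1-m_0^2)\theta_0^k$, which exceeds the right side for a large fixed $k$.

So on such a graph, every configuration has one of these two statistics bounded away from its $\nu_0$-mean. By (P1) and Markov's inequality, $w(\chi)\le e^{-cn}\,\mathbb Ew(\chi)$ with probability tending to one. This proves the second claim. ∎

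At $h=0$, the last estimate also shows that for $\beta>\beta_r$ the zero-magnetization free energy is strictly below its annealed value, as conjectured in [18].
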